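\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\opt}{{\sf opt}}
\newcommand{\II}{{\cal I}}
\newcommand{\pbox}[1]{\begin{center}\fbox{\begin{minipage}{0.96\textwidth}#1\end{minipage}}\end{center}}

\begin{document}

\title{Approximation Schemes for Survivable Networks with Steiner Points in the Plane and in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In the {\sf Survivable Network with Minimum Number of Steiner Points} ({\sf SN-MSP}) problem,
one adds as few points as possible to a set of terminals so that the resulting unit-disk graph
has $r_{uv}$ internally disjoint paths between any terminals $u,v$.
The published ratios in the Euclidean plane are $5$ for requirements at most $2$,
and grow polynomially with the largest requirement $k$.
For every fixed $k$ we give a polynomial time approximation scheme for the requirements
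$r_{uv}=\min\{r_u,r_v\}$ with $r_u\in\{0,\ldots,k\}$, and for rooted requirements.
This includes $k$-connecting all the terminals, or any subset of them.
The same algorithm is an approximation scheme for {\sf Survivable Network} with these requirements
in planar graphs, for edge-, element- and node-connectivity.
Here the costs are arbitrary, Steiner nodes are allowed, and no edge may be bought twice.
\end{abstract}

\section{Introduction}

\subsection{Problems considered}

A network that has to survive failures needs several disjoint paths between its important nodes.
We use the terminology of Cohen and Nutov \cite{CN}.

\begin{definition}
The {\em elements} of a graph $G=(V,E)$ with a set $Q\subseteq V$ of {\em unstable} nodes are the
members of $E\cup Q$. Given requirements $r_{uv}$ on a set $R$ of terminals, a {\em demand} is a pair $uv$
with $r_{uv}>0$. The graph is {\em $(r,Q)$-connected} if each demand $uv$ is joined by $r_{uv}$ paths
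that share no element other than $u,v$.
\end{definition}

The first problem below models wired networks, and the second models the placement of relays in wireless networks.

\pbox{{\sf Survivable Network} ({\sf SN})\\
{\em Instance:} A multigraph $G$ with nonnegative edge costs, a node set $Q$, and requirements $r$.\\
{\em Objective:} A cheapest $(r,Q)$-connected subgraph of $G$.}

\pbox{{\sf Survivable Network with Minimum Number of Steiner Points} ({\sf SN-MSP})\\
{\em Instance:} A finite set $R\subseteq\mathbb{Q}^2$ and requirements $r$ on $R$.\\
{\em Objective:} A smallest multiset $S\subseteq\mathbb{R}^2$ for which the graph on $R\cup S$ that joins
points at distance at most $1$ is $(r,R\cup S)$-connected.}

We adopt the usual convention that distances in {\sf SN-MSP} are polynomial in $|R|$,
so that a solution can be listed in polynomial time.

\begin{definition}
Requirements are {\em $k$-typed} if $r_{uv}=\min\{r_u,r_v\}$ for some types $r_u\in\{0,\ldots,k\}$.
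They are {\em $k$-rooted} if they are at most $k$, and there are at most $k$ terminals, the {\em roots},
such that every demand contains a root.
\end{definition}

The typed case reduces to the rooted case. Take $k$ terminals of largest type as roots, and drop the demands
that contain no root. If fewer than $r_{uv}$ elements separate a dropped pair $uv$, then they miss some root.
That root has type at least $r_{uv}$ and is separated from $u$ or from $v$.

\subsection{Previous work and our results}

For $r\equiv k$, Bredin, Demaine, Hajiaghayi and Rus \cite{BDHR} approximated {\sf SN-MSP} within a polynomial in $k$.
Kamma and Nutov \cite{KN} reduced {\sf SN-MSP} to {\sf SN} at the loss of a factor $O(k^2)$.
For $r\equiv2$, Kashyap, Khuller and Shayman \cite{KKS} obtained ratio $10$, and Calinescu \cite{Cal} obtained ratio $5$.
Cohen and Nutov \cite{CN} extended ratio $5$ to all requirements in $\{0,1,2\}$, gave ratio $1+\ln4+\epsilon$
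for $r\equiv1$, and asked for better ratios. For $k\geq2$ these algorithms put the Steiner points
on segments between terminals, and this restriction already loses a constant factor.
The approximation scheme of Kisfaludi-Bak and Marx \cite{KM} for Steiner trees in geometric intersection graphs
concerns $k=1$, and its objective also counts the terminals.

\begin{theorem}\label{t:msp}
For any fixed $k$ and $\epsilon>0$, {\sf SN-MSP} with $k$-typed or $k$-rooted requirements
admits a $(1+\epsilon)$-approximation algorithm that runs in expected polynomial time.
\end{theorem}

A long chain of terminals of type $0$ is a free link that is too expensive to duplicate.
Hence {\sf SN-MSP} shares its main difficulty with {\sf SN} in planar graphs.
For the latter, Berger and Grigni \cite{BG} gave an approximation scheme for $2$-edge-connected spanning subgraphs.
Zheng \cite{Zh} gave schemes for minimum size $3$-connected spanning subgraphs, and
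Neuwohner, Traub and Zenklusen \cite{NTZ} did so for every $k$.
With Steiner nodes, Borradaile and Klein \cite{BK} and Borradaile and Zheng \cite{BZ} gave schemes for
$2$-typed and $3$-typed edge-connectivity, in the relaxed model where edges may be bought repeatedly.
We do not need this relaxation.

\begin{theorem}\label{t:planar}
For any fixed $k$ and $\epsilon>0$, {\sf SN} in planar multigraphs, with any $Q$ and with $k$-typed or $k$-rooted requirements,
admits a $(1+\epsilon)$-approximation algorithm that runs in expected polynomial time.
\end{theorem}

When links cannot be duplicated, the subproblems of a dynamic program must use disjoint parts of the graph.
We find separators that the unknown optimum crosses rarely {\em on average}.
An average bound is enough along a chain of separators, since skipping the bad ones leaves pieces with two ends.
It is not enough in a tree of separators. The main step is to cut the tree into chain-like bands,
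and to show that the bands can be improved one at a time.

Both theorems are derived in Section~\ref{s:apps} from Theorem~\ref{t:main}, which is proved in Section~\ref{s:main}.
Sections \ref{s:shelter}--\ref{s:flows} prove the statements used there.

\section{Proof of Theorems \ref{t:msp} and \ref{t:planar}}\label{s:apps}

We treat the two problems together. A {\em region} is a closed topological disk on the sphere.
Boundaries of regions cross transversally and finitely often, and no three pass through a point.

\pbox{{\sf Region SN}\\
{\em Instance:} A family $\II$ of regions, each stable or unstable, costs $c\geq0$, and $k$-rooted requirements.
The ends of the demands are the terminals, and have cost $0$.\\
{\em Objective:} A cheapest {\em feasible} family $F\subseteq\II$. Namely, $F$ contains the terminals, and no demand $uv$
can be separated in the intersection graph of $F$ by deleting fewer than $r_{uv}$ unstable regions other than $u,v$.}

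We may assume that the demands form a connected graph. Indeed, we can guess how the components of an optimal solution
partition the roots, add unit demands within each part, and solve the parts separately.
Consequently, an inclusion-minimal feasible family has a connected union.

Every region is declared {\em small} or {\em large}. Large regions have cost $0$, and stable regions are large.
The boundaries of a family $H$ divide the sphere into {\em cells}.
Two cells are adjacent in the planar {\em cell graph} if they share a side.
A cell is {\em small} if it lies in a small region, and is {\em big} otherwise.

\begin{definition}
A family is {\em $\Delta$-sparse} if every cell lies in at most $\Delta$ regions,
the cells in any small region have at most $\Delta$ sides in total,
and a path in the cell graph has at most $\Delta$ cells in any one region.
\end{definition}

Sparsity is inherited by subfamilies.

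\begin{definition}\label{d:tame}
A class of instances is {\em tame} if there are constants $\Delta,\lambda\geq3$ with the following property.
Given a minimal feasible family $X_0$ and $x\in[0,1]^\II$, one can find in expected polynomial time a {\em scaffold}
$X\supseteq X_0$, which may contain new small regions, such that:
\begin{itemize}
\item[{\em (A)}] $c(X)\leq\lambda(c(X_0)+c\cdot x)$, and the boundaries of $X$ form a connected plane graph.
New regions can be eliminated from any feasible family in polynomial time without increasing its cost.
\item[{\em (B)}] Each cell of $X$ has a center, joined to its corners by internally disjoint curves called {\em spokes}.
Each spoke $\sigma$ has a set $N(\sigma)\subseteq\II\setminus X$ of small regions with $x(N(\sigma))\leq1$,
and it touches at most $\lambda(1+|N(\sigma)\cap H|)$ cells of any $\Delta$-sparse family $H$ with $X\subseteq H\subseteq X\cup\II$.
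\item[{\em (C)}] $X\cup O\cup F$ is $\Delta$-sparse whenever $O$ is a minimal feasible family,
and $F$ is a feasible family from which no region outside $X$ can be dropped.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:main}
For fixed $k$ and $\epsilon>0$, {\sf Region SN} on a tame class admits a $(1+\epsilon)$-approximation algorithm
that runs in expected polynomial time.
\end{theorem}

\subsection{Proof of Theorem~\ref{t:planar}}

Scaffolds are obtained from the following decomposition.

\begin{lemma}[\cite{AGGNT}]\label{l:ldd}
Given a planar graph with edge lengths, one can sample in polynomial time a partition into clusters,
each inducing a subgraph of diameter at most $1$, such that an edge of length $\ell$ joins different clusters with probability $O(\ell)$.
\end{lemma}

We describe the construction in a form that also serves for Theorem~\ref{t:msp}.
Take a family $X_1\supseteq X_0$ with $c(X_1)=c(X_0)$, and thin small regions, called {\em gates},
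that cut the complement of $\bigcup X_1$ into {\em tiles}.
Each gate $e$ has a set $N(e)$ of regions, and its length is $x(N(e))$.
Suppose that $\sum_e c(e)x(N(e))=O(c\cdot x)$.
Apply Lemma~\ref{l:ldd} to the graph whose nodes are the tiles and whose edges are the gates.
Repeat until the gates between different clusters cost $O(c\cdot x)$.
Add these gates to $X_1$, and let $X$ be the connected component that contains $X_0$.

Consider a cell of $X$ that lies in no region of $X$. Consecutive tiles along its boundary are separated by a gate that touches $X$
but is not in $X$. So all these tiles are in one cluster, and this cluster lies in the cell.
Route the spokes along a shortest path tree of the cluster, and let $N(\sigma)$ be the union of $N(e)$ over the gates
crossed by $\sigma$. Then $x(N(\sigma))\leq1$. In all other cells put $N(\sigma)=\emptyset$.

Now let $G$ be a plane multigraph. Represent its nodes by disjoint large disks, which are stable if they are not in $Q$.
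Represent its edges by disjoint small strips, each slightly overlapping the disks of its ends.
By Menger's Theorem, this {\sf Region SN} instance is equivalent to the {\sf SN} instance.
The whole family is $O(1)$-sparse, which gives (C).
Let $X_1$ consist of $X_0$ and all the node disks. The other edges are the gates, with $N(e)=\{e\}$.
A spoke outside $\bigcup X$ crosses each gate at most once, and a spoke in a node disk can avoid the strips that are not in $X$.
Thus (A) and (B) hold, and Theorem~\ref{t:main} implies Theorem~\ref{t:planar}.

\subsection{Proof of Theorem~\ref{t:msp}}

Here hidden constants depend on $k$. Fix a square grid of spacing $1/2$ and a grid-aligned box that contains $R$.
Projection onto the box destroys no adjacency, so all points can be kept in the box.
The points in one grid square form a clique. A set has {\em bounded density} if it has $O(1)$ points in each square.

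\begin{lemma}\label{l:kernel}
Let the nodes of a graph be partitioned into cliques. For each pair of adjacent cliques one can mark $O(k^2)$ of their nodes,
so that deleting unmarked nodes does not change which of the remaining pairs can be separated by $j$ nodes, for any $j<k$.
\end{lemma}
\begin{proof}
Take a maximal matching between the two cliques. If it has at least $k$ edges, mark the ends of $k$ of them.
Otherwise mark each matched node and $k$ of its neighbors in the other clique, or all of them if there are fewer.
If an edge between the cliques survives the deletion of fewer than $k$ nodes, then so does an edge with marked ends.
Hence any surviving path can be rerouted through marked nodes. \qed
\end{proof}

In particular, minimal solutions have bounded density.
The {\em pad} of a point, or of a part of a grid edge, consists of $k$ Steiner points at each grid point within distance $2$ of it.
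Its size is at most $\kappa=O(k)$. After fewer than $k$ deletions a pad is still connected, and it still has a neighbor of
every point within distance $1$ of the padded object. So Steiner points may be replaced by their pads.

For constant $t$, the adjacencies of $t$ points to each other, to the terminals, and to the grid points
are given by the signs of polynomially many quadratic polynomials in $2t$ variables.
One $t$-tuple for every realizable sign pattern can be computed in polynomial time \cite{BPR}.
This solves the problem exactly if $\opt\leq k^2/\epsilon$.
Otherwise we can afford to add, at the end, $k$ Steiner points at every root.
They satisfy all demands with adjacent ends, and for the other demands only node cuts matter.

\paragraph{Candidate points.}
Take an optimal solution and a randomly shifted grid of spacing $\lceil\kappa/\epsilon\rceil$.
Replace the Steiner points within distance $1$ of its lines by their pads. For some shift this adds $O(\epsilon)\opt$ points.
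Each square of the coarse grid retains at most $t=O(\kappa^2/\epsilon^2)$ of the original points,
and retained points of different squares are nonadjacent.
Each such tuple may be replaced by the computed tuple that has the same sign pattern.
Hence some solution of size $(1+O(\epsilon))\opt$ lies in a polynomial multiset of {\em candidates}.
It consists of $k$ copies of each grid point and, for each coarse square, a copy of all computed tuples of length at most $t$.

\paragraph{Dense terminals.}
Apply Lemma~\ref{l:kernel} to $R$, partitioned by the grid squares. Call a terminal {\em free} if it is marked, or is a root,
or for some root $v$ is among $k$ terminals $u$ of its square with the largest $r_{uv}$.
The free terminals have bounded density. Their demands imply all the others, since fewer than $k$ nodes miss one of those $k$ terminals.
Drop the other demands. Give cost $0$ to the free terminals, cost $\epsilon$ to the other terminals, and cost $1$ to the candidates.
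By Lemma~\ref{l:kernel}, with each Steiner point as a separate clique, a solution $S$ needs only $O(|S|)$ terminals that are not free.
So the optimum changes by a factor $1+O(\epsilon)$.

\paragraph{Regions.}
Represent each point by a small unstable disk of radius $1/2$. Enlarge and perturb the disks slightly,
so that they are rational and in general position and have the same intersection graph.
Let $X_1$ consist of $X_0$ and the free terminals.
The gates are the maximal parts of grid edges outside $\bigcup X_1$, in a slightly larger box, thickened.
A gate $e$ has cost $\kappa$, so it can be replaced by its pad.
Let $N(e)$ consist of the disks not in $X_1$ within distance $2$ of $e$.
Each of them costs at least $\epsilon$ and is in $O(1)$ sets $N(e)$, since $X_1$ has bounded density.
This gives (A), with $\lambda$ depending on $k$ and $\epsilon$.

A disk meets $O(1)$ tiles. These tiles have constant complexity, so a spoke can be drawn to cross each circle $O(1)$ times.
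If a spoke crosses a gate, then every disk outside $X$ that it meets is in $N(\sigma)$.
Any other spoke stays in one tile or one small cell, and meets $O(1)$ disks of a sparse family.
This gives (B). Lemma~\ref{l:kernel}, with each gate as a separate clique, shows that $O$ and $F\setminus X$ have bounded density, which gives (C).
Thus Theorem~\ref{t:main} implies Theorem~\ref{t:msp}.

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Let $O$ be a minimal optimal family, and let $\delta>0$ be a small constant.
Given a minimal feasible $X_0$ of cost $\beta$, we will find a feasible family of cost at most $c(O)+O(\lambda\delta)\beta$.
The case $c(O)=0$ can be checked directly. Otherwise we start with any feasible family and repeat this step
$O(\log(c(\II)/(\epsilon c(O))))$ times, and obtain ratio $1+\epsilon$ if $\lambda\delta/\epsilon$ is small enough.

\begin{lemma}\label{l:witness}
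Let $F\subseteq H$ contain the terminals and be infeasible. Then some closed curve $\gamma$ visits each cell of $H$ at most once,
separates the ends of a demand $uv$, and meets fewer than $r_{uv}$ regions of $F$, all unstable.
Every feasible family has a region outside $F$ that meets $\gamma$.
\end{lemma}
\begin{proof}
After deleting a violated cut from $F$, the regions $u$ and $v$ are in different components of the union.
So a closed curve in the complement crosses a fixed $uv$-arc an odd number of times.
If it visits a cell twice, split it there into two closed curves, and keep one of odd parity.
The last statement holds since every $uv$-path of regions meets $\gamma$. \qed
\end{proof}

We call $\gamma$ a {\em witness} for $F$.

\subsection{Slabs and bands}

Fix a scaffold $X$. We begin with Baker's layering \cite{Baker}.
As in \cite{NTZ}, a buffer of several layers confines the small cuts.

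The {\em level} of a cell of $X$ is its distance from a fixed cell in the cell graph.
The cells met by one region of $X\cup O$ differ in level by less than $\Delta$.
Choose a residue class modulo $D=O(k\Delta/\delta)$, and call its members {\em cut levels}.
The {\em buffer} consists of the cells whose level is within $4k\Delta$ of a cut level.
A region of $X$ is {\em removable} if it has positive cost and contains no buffer cell.
We choose the class so that the other regions of $X$ cost at most $\delta c(X)$.

Delete the adjacencies between levels $i$ and $i+1$ for every cut level $i$. The resulting components are the {\em slabs}.
The sides of the cells of a slab $\Omega$ form a connected plane graph $A_\Omega$.
The closures of its other faces are the {\em holes} of $\Omega$.
Let $X_\Omega$ be the set of removable regions in $\Omega$, and let $O_\Omega$ be the set of regions of $O$ that avoid the holes.
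The sets $O_\Omega$ are pairwise disjoint.
A curve is {\em interior} to $\Omega$ if neither it, nor any region of $X\cup O$ that it meets, touches a hole.

Let $G_\Omega$ be the intersection graph of $X$ and of all regions that avoid the holes,
in which, for each hole, the regions touching it are identified into a stable node.
An {\em $\Omega$-family} is a family $F\supseteq X\setminus X_\Omega$ such that $F\setminus X$ avoids the holes.

\begin{lemma}\label{l:slab}
Every witness for an $\Omega$-family is interior to $\Omega$. Moreover:
\begin{itemize}
\item[{\em (i)}] An $\Omega$-family is feasible if and only if it is feasible in $G_\Omega$.
\item[{\em (ii)}] $(X\setminus X_\Omega)\cup O_\Omega$ is feasible.
\item[{\em (iii)}] Given a feasible $\Omega$-family for each slab, applying all their changes to $X$ together gives a feasible family.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\gamma$ be a witness for a family that contains all non-removable regions of $X$.
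Since $X$ is feasible, $\gamma$ meets a missing removable region, say in $\Omega$.
If $\gamma$ came within $2\Delta$ levels of a cut level, it would traverse $(4k-2)\Delta$ levels of the buffer.
Each change of level there crosses the boundary of a non-removable region, so $\gamma$ would meet $k$ such regions.
Hence $\gamma$ is interior to $\Omega$.

Now (ii) follows by comparing with $O$ in Lemma~\ref{l:witness}, and (iii) by comparing with the $\Omega$-family.
For (i), a cut in $G_\Omega$ is a cut of the family. Conversely, an interior witness has each identified set on one side,
so it gives a cut in $G_\Omega$. \qed
\end{proof}

Give each hole a center and spokes with $N(\sigma)=\emptyset$.
The spokes in all faces of $A_\Omega$ form a plane graph whose faces are {\em quadrangles}, one around each edge of $A_\Omega$.
All cells of levels below $\Omega$, if there are any, lie in one hole. So this graph has radius $O(D)$.
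Take a BFS tree in it. The spokes outside the BFS tree define a dual spanning tree $T$ on the quadrangles, of maximum degree at most $4$.
Root $T$ arbitrarily.

The {\em territory} of a node $t$ is the union of the quadrangles in its subtree.
It is bounded by a fundamental cycle $\Sigma_t$ of at most $d=O(D)$ spokes; for the root, $\Sigma_t$ is empty.
Assign each removable region to the quadrangle of one edge on its boundary.
Each node $u$ of $T$ receives at most one region. Let $\mu(u)$ be its cost, or $0$ if there is none.

\begin{definition}
The empty tree has {\em rank} $0$. A rooted tree has rank at most $s$ if deleting some path that starts at the root leaves only
trees of rank at most $s-1$. The rank of a set of nodes is the rank of the subtree formed by them and their ancestors.
\end{definition}

This is the Strahler number. Attaching trees of rank at most $s'$ to a tree of rank at most $s$ gives rank at most $s+s'$.
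In particular, rank is subadditive.

Let $s$ be a constant that is fixed below. Scan $T$ bottom-up, and let $B(t)$ be what remains of the subtree of the current node $t$.
If every subtree of $B(t)$ that contains $t$ and has rank at most $s$ weighs at most $\delta\mu(B(t))$, or if $t$ is the root,
then detach $B(t)$ as a {\em band} with {\em top} $t$. The test is a simple dynamic program.
Let $X_B$ be the set of regions assigned to a band $B$.

\begin{lemma}\label{l:core}
Every band $B$ has a subtree that contains its top, has rank $O(\frac{s}{\delta}\ln\frac1\delta)$,
and weighs at least $(1-\delta)\mu(B)$.
\end{lemma}
\begin{proof}
Start with the top. Each component of the rest is a set $B(u)$ that was not detached.
So it has a rooted subtree of rank at most $s$ with more than a $\delta$ fraction of its weight.
Add all these subtrees, and repeat $\lceil\frac1\delta\ln\frac1\delta\rceil$ times. \qed
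\end{proof}

Call this subtree the {\em core} of $B$. Number its nodes in preorder, always visiting a child of largest rank last.
Give every other node of $T$ the number of its nearest core node.
The rank drops at every child that is not last. Hence for any $p$, a constant number of edges of $T$ join numbers at most $p$ to larger numbers,
and the fundamental cycles of these edges contain the border between the two sets of quadrangles.
For a core node $u$ with number $p$, let $\Sigma^u$ be the set of spokes on these cycles for $p-1$ and for $p$. Its size is bounded by a constant.

\subsection{The algorithm}

We need two statements. The first says that most of a band is cut off from the outside once a few regions are retained.
Given a node $t$, call a region {\em enclosed} if it is small, avoids the holes, and lies in the interior of the territory of $t$.

\begin{theorem}\label{t:shelter}
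For all $k,\Delta,\delta,b$ there is an $s$ with the following property.
Let $H\supseteq X$ be a $\Delta$-sparse $\Omega$-family, and suppose that $\Sigma_t$ touches at most $b$ cells of $H$ in $\Omega$.
Then one can call some enclosed regions of $H$ {\em sheltered}, and choose $E\subseteq X_\Omega$ whose nodes have rank at most $s$,
with $E=\emptyset$ if $t$ is the root, so that the following holds.
For any weights $\omega\geq0$ on $H$ there is $Z\subseteq H$ with $\omega(Z)\leq\delta\omega(H)$, such that for every interior closed curve
$\gamma$ that visits each cell of $H$ at most once:
\begin{itemize}
\item[{\em (i)}] If $\gamma$ meets a sheltered region, then either all small regions of $H$ that it meets are enclosed,
or it meets $k$ regions of $H$, each of which is large or is an enclosed member of $Z$.
\item[{\em (ii)}] If $\gamma$ meets a region of $X_\Omega\setminus E$ that is assigned to the subtree of $t$,
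then the conclusion of {\em (i)} holds with ``sheltered'' in place of ``enclosed''.
\end{itemize}
\end{theorem}

We fix $s$ by this theorem, with $b=\lambda d(1+4/\delta^2)$. Note that $b$ does not depend on~$s$.

The second statement concerns an arbitrary graph $G$ with $k$-rooted requirements.
Feasibility of a node set is defined by node cuts, as in {\sf Region SN}, and stable nodes cost $0$.
Let $F$ be feasible, and let $Y_0\subseteq F$ be a set of non-terminals.
A {\em move} is a pair $(Y,J)$ with $Y\subseteq Y_0$ and $J\cap F=\emptyset$ such that $(F\setminus Y)\cup J$ is feasible.
Suppose that all nodes and edges have integer {\em positions}.
A node of a subgraph {\em crosses} the gap between two consecutive positions if it and its edges in the subgraph are not all on one side.
The move is {\em $w$-narrow} if each gap next to the position of a node of $Y$ is crossed by at most $w$ nodes of $G[F\cup J]$.

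\begin{theorem}\label{t:move}
Fix $k,w,\delta$. Suppose that the nodes of $Y_0$ have distinct positions, and that each has at most $w$ neighbors in $F$.
Given node costs $c,\hat c$, one can find in polynomial time a move $(Y,J)$ such that
$c(Y)-\hat c(J)\geq c(Y^*)-(1+\delta)\hat c(J^*)$ for every $w$-narrow move $(Y^*,J^*)$.
\end{theorem}

We apply this to a band $B$ in the graph $G_\Omega$, where $Y_0$ is the set of regions assigned to the core.
The position of a removable region is the number of its node.
Any other region gets the number of a quadrangle that it meets, and an edge gets the number of a quadrangle in which its two regions intersect.
A node that crosses a gap next to the number of a core node $u$ must then touch $\Sigma^u$.
For this purpose an identified node is viewed as including its holes.

To discourage the crossing of spokes, define for a set $\Sigma$ of spokes and a region $i$ the fraction
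$\phi_\Sigma(i)=|\{\sigma\in\Sigma:i\in N(\sigma)\}|/|\Sigma|$, with $\phi_\emptyset=0$. Put
\[
\pi=\sum_{\text{bands }B\text{ with top }t}\mu(B)\,\phi_{\Sigma_t}+\sum_{\text{core nodes }u}\mu(u)\,\phi_{\Sigma^u},
\qquad \hat c=c+\delta\pi ,
\]
where the sums range over all slabs. By (B),
\begin{equation}\label{e:pi}
\pi\cdot x\leq2c(X).
\end{equation}
Let $n=|\II|$ and $\Lambda=6\lambda$, and let $w$ be a sufficiently large constant.
Coordinates of $x$ whose regions cost more than $\beta$ are kept at $0$ and are ignored.

\pbox{{\bf Band Replacement Algorithm}\\
{\em Initialization:} $x\gets0$.\\
{\em Repeat} $n^2\Lambda^2+1$ times:
\begin{enumerate}
\item If $c\cdot x>2\beta$, set $y\gets-c$ and go to step 5.
\item Build a scaffold $X$ for $X_0$ and $x$, its slabs and bands, and $\pi$. Set $y\gets\pi$.
\item In each slab start with $F=X$ and scan the bands top-down. For each band apply to $F$ the move given by Theorem~\ref{t:move},
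and then drop regions of $F\setminus X$ as long as $F$ stays feasible.
\item Combine the slabs as in Lemma~\ref{l:slab}(iii), and record the result.
\item Set $x\gets x+y/(n\Lambda^2\beta)$, and truncate its coordinates to $[0,1]$.
\end{enumerate}
{\em Return} the cheapest recorded family.}

Step 5 is the perceptron update \cite{Nov}, used in the manner of round-or-cut algorithms \cite{CFLP}.

\begin{lemma}\label{l:learn}
Some iteration executes steps 2--4 with $\pi(O)\leq3c(X)$.
\end{lemma}
\begin{proof}
In step 2 we have $\beta\leq c(X)\leq3\lambda\beta$. Thus the entries of $y$ are always at most $\Lambda\beta$ in absolute value.
If the lemma fails, then by (\ref{e:pi}) every iteration has $y\cdot(\chi^O-x)\geq\beta$, where $\chi^O$ is the incidence vector of $O$.
Each iteration then decreases $\|\chi^O-x\|^2$ by at least $1/(n\Lambda^2)$. This quantity is initially at most $n$, a contradiction. \qed
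\end{proof}

\subsection{The approximation ratio}

Consider an iteration as in Lemma~\ref{l:learn}, and let $J$ be the set of all regions added by its moves.
The empty move is narrow, so each move removes at least as much $c$-cost as it adds $\hat c$-cost.
Hence $\hat c(J)\leq c(X)$, and $\pi(O\cup J)\leq4c(X)/\delta$.

Call a band with top $t$ {\em good} if $\phi_{\Sigma_t}(O\cup J)\leq4/\delta^2$.
Call a core node $u$ {\em good} if $\phi_{\Sigma^u}(O\cup J)\leq4/\delta^2$.
By Markov's inequality, the other bands and core nodes weigh at most $\delta c(X)$ in total.
By (B), Theorem~\ref{t:shelter} applies at the top of a good band to every sparse $\Omega$-family between $X$ and $X\cup O\cup J$.
By the definition of a band, it then gives
\begin{equation}\label{e:E}
c(E\cap X_B)\leq\delta\mu(B).
\end{equation}

We first divide $O$ among the bands. This plays the role that the decomposition into small components \cite{DZF} plays for Steiner trees.

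\begin{lemma}\label{l:split}
There are sets $Y_B\subseteq X_B$ and $O_B\subseteq O_\Omega$, for the good bands $B$ of all slabs $\Omega$,
such that each $(X\setminus Y_B)\cup O_B$ is feasible, and
\[
\sum_B\hat c(O_B)\leq c(O)+O(\delta)c(X),\qquad \sum_B c(X_B\setminus Y_B)=O(\delta)c(X).
\]
\end{lemma}
\begin{proof}
Scan the bands of a slab bottom-up. Let $K$ consist of $X\setminus X_\Omega$ and the sets $X_B$ of the scanned bands.
We maintain $O'\subseteq O_\Omega$ such that $K\cup O'$ is feasible. Initially $O'=O_\Omega$, by Lemma~\ref{l:slab}(ii).
A band that is not good leaves $O'$ unchanged.

For a good band $B$, apply Theorem~\ref{t:shelter} at its top to $H=X\cup O'$. Let $P_B$ be the set of sheltered regions of $O'$.
Let $\omega$ be the sum of $\hat c$ restricted to $P_B$ and $c$ restricted to $X_B$. Put
\[
Y_B=X_B\setminus(E\cup Z),\qquad O''=O'\setminus(P_B\setminus Z),
\]
and let $O_B$ consist of $P_B$ and the large regions of $O'$. Thus $\hat c(O_B)=\hat c(P_B)$.

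Suppose that $(X\setminus Y_B)\cup O_B$ has a witness $\gamma$. Since $X$ is feasible, $\gamma$ meets $Y_B$, so (ii) applies.
The family contains all large regions of $H$ and all sheltered members of $Z$, so $\gamma$ cannot meet $k$ of them.
Hence $\gamma$ meets only large and sheltered regions. But then every region of the feasible family $K\cup O'$ that meets $\gamma$
is in our family. This contradicts Lemma~\ref{l:witness}.

Suppose that $K\cup X_B\cup O''$ has a witness $\gamma$. It meets $P_B$, so (i) applies.
The family contains all large regions of $H$ and all enclosed regions of $X\cup Z$.
Hence the second alternative of (i) is impossible, and the first contradicts the feasibility of $X$.
So we may continue with $O''$.

A region of $P_B$ can be used again only if it is in $Z$. Summing over all slabs,
\[
\sum_B\hat c(P_B)\leq\hat c(O)+\delta\sum_B\big(\hat c(P_B)+\mu(B)\big).
\]
Since $\hat c(O)\leq c(O)+3\delta c(X)$ and $c(O)\leq c(X)$, the first bound follows.
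The second follows from (\ref{e:E}) and the bound on $\omega(Z)$. \qed
\end{proof}

These replacements are valid for $X$. We next show that they almost survive the earlier moves of the algorithm.

\begin{lemma}\label{l:survive}
Let $F$ be the current family when step 3 reaches a good band $B$.
There is $Y'_B\subseteq Y_B$ with $c(Y_B\setminus Y'_B)\leq2\delta\mu(B)$ such that $(F\setminus Y'_B)\cup O_B$ is feasible.
\end{lemma}
\begin{proof}
By (C), $H=X\cup O_B\cup F$ is sparse. Apply Theorem~\ref{t:shelter} to $H$, with $\omega$ equal to $c$ on $X_B$ and to $0$ elsewhere.
Put $Y'_B=Y_B\setminus(E\cup Z)$. The bound on the cost follows from (\ref{e:E}).

As the bands are scanned top-down, $F$ still contains all enclosed regions of $X$.
So $(F\setminus Y'_B)\cup O_B$ contains all large regions of $H$, and all its enclosed regions except $Y'_B$.
A witness for this family meets $Y'_B$, because $F$ is feasible.
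The second alternative of (ii) is impossible, since $Z\cap Y'_B=\emptyset$.
The first contradicts the feasibility of $(X\setminus Y_B)\cup O_B$. \qed
\end{proof}

Let $Y^*_B$ consist of the regions of $Y'_B$ that are assigned to good core nodes.
For such a node $u$, by (B) and sparsity, $\Sigma^u$ touches a constant number of nodes of $G_\Omega[F\cup O_B]$.
Hence $(Y^*_B\setminus O_B,\ O_B\setminus F)$ is a $w$-narrow move.
By Theorem~\ref{t:move}, and since $c\leq\hat c$, the algorithm saves at least $c(Y^*_B)-(1+\delta)\hat c(O_B)$ at $B$.
By the choice of the buffer and Lemmas \ref{l:core}, \ref{l:split} and \ref{l:survive}, we have $\sum_Bc(Y^*_B)\geq(1-O(\delta))c(X)$.
The recorded family therefore costs at most
\[
c(X)-\sum_Bc(Y^*_B)+(1+\delta)\sum_B\hat c(O_B)\leq c(O)+O(\delta)c(X)\leq c(O)+O(\lambda\delta)\beta .
\]
Eliminating the new regions by (A) gives the family that we promised.

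\section{Proof of Theorem~\ref{t:shelter}}\label{s:shelter}

In this section all cells are cells of $H$. Let $\partial$ consist of the cells in $\Omega$ that touch $\Sigma_t$,
together with all cells of the small regions that contain one of them. Then $|\partial|\leq b\Delta^2$.

\begin{definition}
A cell $z$ is {\em $\ell$-exposed} if there is a connected set $W$ of at most $\ell$ cells that contains $z$ and meets $\partial$,
such that $z$ remains connected to $\partial$ in $W\setminus\{y\}$ for every big cell $y\neq z$.
A small region is $\ell$-exposed if one of its cells is.
\end{definition}

The following lemma is the reason for using rank. It is related in spirit to the theorem of Marx, O'Sullivan and Razgon \cite{MOR}
that all small minimal cuts between two nodes lie in a part of bounded treewidth.

\begin{lemma}\label{l:rank}
The nodes of $T$ whose regions are $\ell$-exposed have rank bounded by a function of $\ell$, $\Delta$ and $b$.
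\end{lemma}
\begin{proof}
We use three facts about a set $M$ of nodes. The first two follow from the definition of rank by induction.
\begin{itemize}
\item[(a)] If $M$ has rank more than $h$, then $T$ contains a subdivided complete binary tree with $2^h$ leaves, all in $M$.
\item[(b)] A set of rank $j$ contains at most $(h+1)^j$ of these leaves.
\item[(c)] If $M$ has an order in which every prefix can be separated from the rest by deleting $j$ edges of $T$, then $M$ has rank at most $2j+1$.
\end{itemize}
For (c), delete the paths from the root to the first and to the last node of $M$.
Every cut in question has an edge on these paths, so induction applies to each remaining subtree with $j-1$.

Draw each node of $T$ at a point of its edge of $A_\Omega$. Draw each edge of $T$ closely along the two half-edges of $A_\Omega$ that it connects.
A curve that passes through $j$ cells can then be drawn to meet $O(j)$ edges of $T$.
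For a node $u$ with a region, let $z_u$ be the cell of that region next to the point $u$. This cell is small.

For cells $y,y'$ let $M(y,y',j)$ be the set of nodes $u$ for which there are paths from $z_u$ to $y$ and to $y'$,
of total length at most $j$, with no common big cell.
If the region of $u$ is $\ell$-exposed, then $z_u$ is $(\ell+\Delta)$-exposed.
By Menger's Theorem, $u\in M(y,y',2\ell+2\Delta)$ for some $y,y'\in\partial$.
By subadditivity it suffices to bound the rank of every $M=M(y,y',j)$ by some $s_j$. We use induction on $j$, with $s_{-1}=0$.

Suppose that $y$ is small. At most $\Delta$ nodes have $z_u=y$, and each other node of $M$ is in $M(y'',y',j-1)$
for one of the at most $\Delta$ neighbors $y''$ of $y$. The same holds if $y'$ is small.

So let $y,y'$ be big, and hence distinct. Fix the two paths for each $u\in M$.
The nodes whose paths use a given cell $z\notin\{y,y'\}$ lie in $M(z,y',j-1)\cup M(y,z,j-1)$, and so have rank at most $2s_{j-1}$.
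Suppose that $M$ has rank more than $h$, and take the leaves given by (a).
By (b), we can greedily choose a set $M'$ of at least
\[
2^h\big/\big((j+1)(h+1)^{2s_{j-1}}\big)
\]
leaves whose pairs of paths share no cells other than $y,y'$.

For each $u\in M'$, draw along its paths a simple curve from a fixed point of $y$ to a fixed point of $y'$ that passes through $u$.
These curves can be made internally disjoint, and each meets $O(j)$ edges of $T$.
They are cyclically ordered, and any two of them form a closed curve that separates the two intervals between them.
By (c), $M'$ has rank $O(j)$. By (b), $|M'|\leq(h+1)^{O(j)}$.
The two bounds on $|M'|$ bound $h$ in terms of $j$ and $s_{j-1}$. \qed
\end{proof}

The set $Z$ comes from a theorem of Dvo\v{r}\'ak and Sereni. They bound the treedepth of the remaining graph, and thus the length of its paths.

\begin{lemma}[\cite{DS}]\label{l:DS}
For every $\eta>0$ there is an $L_0$ such that every planar graph with nonnegative node weights has a node set,
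of at most an $\eta$ fraction of the total weight, that meets every path on $L_0$ nodes.
\end{lemma}

Give each cell the total $\omega$-weight of the small regions that contain it or one of its neighbors.
These weights sum to at most $2\Delta\omega(H)$. Apply Lemma~\ref{l:DS} to the cell graph with $\eta=\delta/(2\Delta)$,
and let $Z$ consist of the small regions that contain a chosen cell or a neighbor of one. Then $\omega(Z)\leq\delta\omega(H)$.

A path that leaves a chosen cell crosses the boundary of a region that is large or is in $Z$.
By sparsity, one region accounts for at most $2\Delta$ steps of the path. So with $L=2k\Delta(L_0+1)$ we have:
\begin{itemize}
\item[($*$)] Every path on $L$ cells meets $k$ regions, each of which is large or is in $Z$.
\end{itemize}
The constant $L$ does not depend on $\omega$. From now on, {\em exposed} means $(L+2)$-exposed.
An enclosed region is sheltered if it is not exposed.
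Let $E$ be the set of $(4L+2\Delta+7)$-exposed regions of $X_\Omega$. Lemma~\ref{l:rank} gives the bound $s$.
If $t$ is the root, then $\partial$ and $E$ are empty.

Let $\gamma$ be as in the theorem. An arc of $\gamma$ that starts in the territory and has no cell of $\partial$ stays in the territory,
and all small regions that it meets are enclosed.

We prove (i). Let $z$ be a cell of $\gamma$ in a sheltered region.
If $\gamma$ has no cell of $\partial$, or has exactly one and it is big, then the first alternative holds.
Otherwise, follow $\gamma$ from $z$ in both directions up to the first cells of $\partial$. These are either distinct cells or one small cell.
If the resulting arc had at most $L+2$ cells, then $z$ would be exposed.
So ($*$) applies to the arc without its ends, and gives the second alternative.

We prove (ii). Call a cell a {\em stop} if it is exposed or lies in an exposed region. Every cell of $\partial$ is a stop.
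Let $z$ be a cell of $\gamma$ in the given region. As this region is not in $E$, it is enclosed and $z$ is not a stop.
Take the maximal arc of $\gamma$ through $z$ that has no stop. All small regions that it meets are sheltered.
If it has at least $L$ cells, then ($*$) gives the second alternative.
If $\gamma$ has no stop, or has exactly one and it is big, then the first alternative holds.

In the remaining case, the arc has fewer than $L$ cells and leads to stops $z_1,z_2$ that are distinct or small.
For each $z_i$ that is not itself exposed, take the cells of an exposed region that contains it.
Let $W$ consist of the arc, $z_1,z_2$, these cells, and two sets that certify the exposure at $z_1$ and $z_2$.
For any big cell $y$, one of the two directions leads from $z$ to some $z_i\neq y$ and avoids $y$.
From $z_i$ we reach $\partial$ in $W\setminus\{y\}$.
As $|W|\leq4L+2\Delta+7$, the given region is in $E$. This contradiction proves (ii).

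\section{Proof of Theorem~\ref{t:move}}\label{s:move}

We use dynamic programming over the gaps. The part of the graph between two consecutive narrow gaps may be large.
It is handled by the following theorem, which is proved in Section~\ref{s:flows}.

\begin{theorem}\label{t:flows}
Fix $q$ and $\delta>0$. We are given a graph with node costs, at most $q$ terminals of cost $0$, and at most $q$ triples $(A_j,B_j,\rho_j)$,
where $A_j,B_j$ are disjoint sets of terminals. We seek a cheapest node set that contains, for each $j$, $\rho_j$ node-disjoint
$A_jB_j$-paths with no terminal as an inner node. This problem has a polynomial time $(1+\delta)$-approximation algorithm.
\end{theorem}

Such a part may also contain many terminals. The next lemma reduces their number.

\begin{lemma}\label{l:sample}
Given a graph, a node $z$ and a node set $U$, one can find in polynomial time $U'\subseteq U$, of size bounded in terms of $k$, such that
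after any deletion of fewer than $k$ nodes, if $z$ reaches $U$ then $z$ reaches $U'$.
\end{lemma}
\begin{proof}
Greedily take a minimal $U'$ with this property. For each $u\in U'$, some deletion leaves $u$ as the only node of $U'$ reachable from $z$.
The anti-isolation lemma of Marx (see \cite{PW}) states that if, in a digraph, each of $m$ nodes can be made the only one of them
reachable from $z$ by deleting at most $k$ arcs, then $m\leq2^{O(k)}$. Apply it after splitting each node into an arc. \qed
\end{proof}

A {\em pattern} on a node set $B$ labels each node by $0$, $1$ or $*$, where only unstable nodes may get $*$.
The {\em cut function} of a graph on $B$ assigns to a pattern the least number of unstable nodes outside $B$ whose deletion,
together with the starred nodes, separates the $0$'s from the $1$'s. Values are truncated at $k$.
Suppose that several graphs overlap only in their sets $B$. Then their cut functions determine, monotonically,
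the cut function of their union on any subset of these sets: minimize the sum over all extensions of the pattern, adding $1$ for each newly starred node.

A {\em state} at a gap $p$ consists of:
\begin{itemize}
\item a set $B_p$ of at most $w+k$ nodes, which includes the roots and all nodes of $G[F]$ that cross $p$;
\item a subset of $B_p\cap Y_0$ that is marked as {\em removed};
\item functions $f^-_p,f^+_p$ from the patterns on the other nodes of $B_p$ to $\{0,\ldots,k\}$.
\end{itemize}
The functions are lower bounds on the cut functions of the solution before and after $p$.
At the two extreme gaps $B_p$ is the set of roots; at the first $f^-_p=0$, and at the last $f^+_p=0$.

A {\em step} joins states at gaps $p<p'$, and removes at most one node of $Y_0$ positioned between them.
The removal marks must be consistent. A node of $B_p$ positioned after $p'$ must be in $B_{p'}$,
and a node of $B_{p'}$ positioned before $p$ must be in $B_p$.
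The {\em piece} of the step is the subgraph induced by $B_p\cup B_{p'}$ and the nodes positioned between the gaps, without the removed nodes.

Let $B^0$ consist of the nodes of the piece that are in $B_p\cup B_{p'}$, or are neighbors in $F$ of a node that the step or one of its two states removes.
Apply Lemma~\ref{l:sample} in the part of $G[F]$ that lies in the piece. Do this for each $z\in B^0\cap F$, each root $v$ and each $\rho\leq k$,
with $U=\{u:r_{uv}\geq\rho\}$. The {\em bag} of the step is the union of $B^0$ and all the sets $U'$. It has constant size.

The step also chooses a function $f$ on the patterns of the bag, subject to three conditions.
Combining $f^-_p$ with $f$ gives at least $f^-_{p'}$. Combining $f$ with $f^+_{p'}$ gives at least $f^+_p$.
Combining $f^-_p$, $f$ and $f^+_{p'}$ shows that every demand inside the bag is satisfied.

We then look for a cheapest node set in the piece whose cut function is at least $f$.
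Nodes of $F$ and of the bag are free, and the others have cost $\hat c$.
Replace each bag node and each stable node by $k$ twins. By Menger's Theorem, each pattern becomes a triple as in Theorem~\ref{t:flows}, and we apply that theorem.
The value of the step is the $c$-cost of the node that it removes, minus the cost of the set found,
minus the $\hat c$-cost of the bag nodes outside $F$ that are positioned between the gaps.
There are polynomially many steps, so a sequence of maximum value can be found in polynomial time.

A narrow move $(Y^*,J^*)$ gives a sequence of value at least $c(Y^*)-(1+\delta)\hat c(J^*)$.
Use the gaps next to $Y^*$, the roots and the nodes of $G[F\cup J^*]$ that cross them, and the true cut functions.

Conversely, take any sequence. Let $F'$ consist of the nodes of $F$ that are not removed, the bags, and the sets found.
The pieces that contain a given node are consecutive, and they overlap only in the sets $B_p$.
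By induction, $f^-_p$ and $f^+_p$ are valid lower bounds. So $F'$ satisfies every demand that lies in a bag.

Suppose that a set $C$ with $|C|<r_{uv}$ separates in $F'$ a root $v$ from a terminal $u$ that is in no bag.
Since $F$ is feasible, $G[F]\setminus C$ has a $uv$-path. This path reaches a node $z\in B^0$ of the piece of $u$
before it leaves the piece or meets a removed node.
By Lemma~\ref{l:sample}, $z$ is connected in $G[F']\setminus C$ to a terminal $u'$ of the bag with $r_{u'v}\geq r_{uv}$.
Then $C$ separates $u'$ from $v$, a contradiction. Hence $F'$ is feasible, and the sequence defines a move of the same value.

\section{Proof of Theorem~\ref{t:flows}}\label{s:flows}

We may assume that $\rho_j\leq q$. The union of minimum cost flows for the triples is a solution,
and its cost $\beta$ satisfies $\opt\leq\beta\leq q\cdot\opt$.
For a node set $J$, let $\opt_J$ be the optimum after the costs in $J$ are set to $0$.

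\begin{lemma}\label{l:progress}
There is $\theta=\theta(q)>0$ such that one can list in polynomial time node sets, one of which satisfies
$c(J)+\opt_J\leq\opt$ and $\opt_J\leq(1-\theta)\opt$.
\end{lemma}

The lemma implies the theorem. Branch over the list for $\lceil\theta^{-1}\ln(q/\delta)\rceil$ rounds, and finish with the union of flows.
On some branch the last step costs at most $\delta\cdot\opt$, and all the others together cost at most $\opt$.

To prove the lemma, assume $\opt>0$, and let $O$ be an optimal solution, viewed as the union of its paths. Its degrees are at most $2q$.
Let $K=12q^4$, let $N$ be a large multiple of $300K$ that depends only on $q$, and put $\theta=1/(4q^4N)$ and $\tau=\theta\beta$.
We list all singletons, so we may assume that every node of $O$ costs less than $\tau$.

\begin{lemma}\label{l:chain}
One can list in polynomial time chains $S_1\subseteq\cdots\subseteq S_{N/(600K)}$ of node sets, with all terminals in $S_1$, such that in one of them
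each $S_a$ is left by at most $K'=40qK+q^2$ edges of $O$, and $c(O\cap(S_{a+1}\setminus S_a))\geq\tau$ for each $a$.
\end{lemma}
\begin{proof}
A {\em layout} assigns a closed interval $I(v)$ to each non-terminal, so that the intervals of adjacent nodes intersect.
Its {\em excess} is $\sum_v\max\{0,|I(v)|-c(v)\}$. We first show that a useful layout exists.

Let $c'=c/(2q)$ on $O$ and $c'=c$ elsewhere. For each triple take a flow of minimum $c'$-cost; this cost is at most $\opt/(2q)$.
The union of these flows costs at least $\opt$, and at most $\opt/2$ of this is outside $O$.
So some path $P$ of some flow has $c(P\cap O)\geq\opt/(2q^2)$.

By LP duality there are $y(v)\geq0$, supported on that flow, such that all its paths are shortest $A_jB_j$-paths for the node lengths $c'+y$.
Give each node $v$ the interval of length $c'(v)+y(v)$ that starts at its distance from $A_j$, not counting $v$ itself. Unreachable nodes get $\{0\}$.
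This is a layout, and along each path of the flow the intervals do not overlap.
Keep a part of length $c'(v)$ in the interval of each $v\in P\cap O$, and collapse the rest of the line.
The line shrinks to a segment that starts at $0$, of length between $\opt/(4q^3)\geq N\tau$ and $\opt/(2q)$.
Only nodes of the flow have excess, so the excess is at most $\beta$.
There are distinct inner nodes $z_1,\ldots,z_N$ of $P$, in this order, with $i\tau\in I(z_i)$.
The subpath $P_i$ from $z_i$ to $z_{i+1}$ has $c(P_i\cap O)\geq\tau$.

The algorithm guesses $z_1,\ldots,z_N$. It then finds by linear programming some layout of excess at most $\beta$ with $i\tau\in I(z_i)$ for all $i$.
In this layout the intervals of $O\cup P$ have total length at most $3\beta=KN\tau$.
Call a point {\em thin} if it lies in the intervals of at most $20K$ nodes of $O$.
Call $P_i$ {\em short} if its intervals have total length at most $40K\tau$.
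The points that are not thin have measure at most $N\tau/20$, and fewer than $N/20$ subpaths are not short.

Divide $[0,N\tau]$ into windows of length $300K\tau$. At least half of them have both a thin point $p$ in their first fifth,
and a point $i\tau$ with $P_i$ short in their middle fifth. The intervals of this $P_i$ lie in the window, to the right of $p$.
For each such $p$, take the set that consists of the terminals and the nodes with $\min I(v)\leq p$.
An edge of $O$ that leaves this set starts at a terminal or at a node whose interval contains $p$.
So these sets form the required chain. A layout has only linearly many sets of this form, so all chains can be listed. \qed
\end{proof}

Fix such a chain. Subdivide edges by free nodes, so that no edge skips a layer $S_{a+1}\setminus S_a$.
For $a<b$, the maximum number of node-disjoint paths in $O$ from $S_a$ to the complement of $S_b$ is at most $K'$.
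By Ramsey's Theorem we can pass to a subchain on which this number is always the same, say $m$.
The subchain is as long as we wish if $N$ is large. Renumber it, and fix $m$ disjoint paths in $O$,
directed from its first set to the complement of its last set. Call them {\em strands}.

By Menger's Theorem, some set $C_i$ of $m$ nodes separates $S_{5i}$ from the complement of $S_{5i+1}$ in $O$.
It lies in $S_{5i+2}\setminus S_{5i-1}$ and has exactly one node on each strand.
Let $L_i$ be the set of nodes reachable from $S_{5i}$ in $O\setminus C_i$.
All nodes of $O$ in the layer $W_i=S_{5i+3}\setminus S_{5i+2}$ lie {\em between} $C_i$ and $C_{i+1}$, that is, in $L_{i+1}\setminus(L_i\cup C_i)$.

At most $2K'$ edges of the strands enter or leave $W_i$. Let $J_i$ be a cheapest system of disjoint paths in $G[W_i]$ that links the heads of the entering
edges to the tails of the leaving edges, in any pairing. This is a minimum cost flow, so by guessing these edges we can put $J_i$ on our list.
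The strands show that $c(J_i)\leq c(O\cap W_i)$.
Substitute $J_i$ for the parts of the strands in $W_i$. Apart from cycles, this again gives $m$ disjoint paths from $C_i$ to $C_{i+1}$.
They may join the strands in a different way, according to a permutation $\psi_i$.

For each $i$, record the product $\psi_{i-1}\cdots\psi_1$. For each triple and each strand, also record the net flow of that triple in $O$
from the node of the strand in $C_i$ to the nodes outside $L_i\cup C_i$. This number is $-1$, $0$ or $1$.
The number of possible records depends only on $q$, so two indices $a<b$ have the same record.

Delete from $O$ everything between $C_a$ and $C_b$, and insert the rerouted strands together with $J_a,\ldots,J_{b-1}$.
Since $\psi_{b-1}\cdots\psi_a$ is the identity, each rerouted path joins the two nodes of one strand in $C_a$ and $C_b$.
For each triple, keep its flow on the edges inside $L_a\cup C_a$ and on the edges with an end outside $L_b\cup C_b$,
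and send the recorded amounts along the rerouted paths.
The records agree, so flow is conserved, and each node carries at most one unit.
Hence we have a solution $O'\supseteq J_a$ with
\[
c(O'\setminus J_a)\leq\opt-c(O\cap W_a).
\]
Since $c(O\cap W_a)\geq\max\{c(J_a),\theta\cdot\opt\}$, the set $J_a$ is as required in Lemma~\ref{l:progress}.

\section{Conclusions}

For every fixed $k$, and for typed or rooted requirements, we obtained approximation schemes for node-connectivity {\sf SN-MSP} in the plane
and for {\sf SN} in planar graphs. We did not settle arbitrary pairwise requirements, even in $\{0,1,2\}$.
The obstacle is Theorem~\ref{t:move}, which needs every demand to contain a root; Theorem~\ref{t:shelter} does not depend on the demands.
Theorem~\ref{t:msp} also does not cover the variant in \cite{CN} where some terminals are stable.
Finally, the degree of our polynomial grows very quickly with $k$ and $1/\epsilon$,
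and it would be interesting to know whether it can be made independent of $\epsilon$.

\end{document}
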